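\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Remarks}[Theorem]{Remarks}

\title{P\'olya's Conjecture for the Clamped Plate\\ and Buckling Problems of Large Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the generalized P\'olya conjecture for the polyharmonic operator $\Delta^m$, in every dimension $n$, for all but finitely many orders $m$. If $m\ge m_0(n)$, then every clamped eigenvalue of every open subset of $\R^n$ of finite measure exceeds its Weyl term. No assumption is made on the topology of the set, on its boundary or on the index of the eigenvalue. More precisely, the counting function at frequency $t$ is bounded by the Weyl term of the set of points at distance more than $m/(50t)$ from the boundary. For the same orders, we prove an inequality of Payne type between clamped and membrane eigenvalues, with a shift of the index of optimal order $k^{1-1/n}$. Both results extend to the buckling problems of order $m$ and to differential forms.

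\medskip
\noindent\emph{2020 Mathematics Subject Classification:} 35P15; 35J40; 58C40
\end{abstract}

\section{Introduction}

Let $\Omega$ be a nonempty open subset of $\R^n$, $n\ge2$, of finite measure $|\Omega|$, and let $\Delta=-\sum_i\partial_i^2$. Given integers $m\ge1$ and $1\le j\le m-1$, we study the clamped plate problem of order $m$,
\begin{equation}\label{clamped}
\begin{aligned}
&\Delta^m f=\Gamma f\quad&&\textrm{on }\Omega,\\
&f=\partial_\nu f=\dots=\partial_\nu^{m-1}f=0\quad&&\textrm{on }\partial\Omega,
\end{aligned}
\end{equation}
and the buckling problems of order $m$,
\begin{equation}\label{buckling}
\begin{aligned}
&\Delta^m f=\Lambda\Delta^j f\quad&&\textrm{on }\Omega,\\
&f=\partial_\nu f=\dots=\partial_\nu^{m-1}f=0\quad&&\textrm{on }\partial\Omega.
\end{aligned}
\end{equation}
When $\partial\Omega$ is not smooth, the boundary conditions mean that $f\in H^m_0(\Omega)$. The spectra are discrete and positive. We list them in nondecreasing order, with multiplicities, as $\bigl(\Gamma^{(m)}_k\bigr)_{k\ge1}$ and $\bigl(\Lambda_k^{(m,j)}\bigr)_{k\ge1}$. The numbers $\lambda_k=\Gamma_k^{(1)}$ are the Dirichlet eigenvalues, and $m=2$ gives the two classical problems of plate theory.

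Let $\omega_n$ be the volume of the unit ball. By Weyl's law, $\Gamma_k^{(m)}\sim W_k^m$ as $k\to\infty$, where
\[
W_k=4\pi^2\biggl(\frac{k}{\omega_n|\Omega|}\biggr)^{2/n}.
\]
In 1954, P\'olya~\cite{Polya54} conjectured that $\lambda_k\ge W_k$ for all $k$, and in 1961 he proved this for tiling domains~\cite{Polya61}. The corresponding statement for arbitrary order,
\begin{equation}\label{GP}
\Gamma_k^{(m)}\ge W_k^m\qquad\textrm{for all }k\ge1,
\end{equation}
is the \emph{generalized P\'olya conjecture} of Ku, Ku and Tang~\cite{KKT}.

On general domains, \eqref{GP} is known up to the factor $\frac{n}{n+2m}$. This is due to Berezin~\cite{Berezin} and Li and Yau~\cite{LiYau} for $m=1$, and to Levine and Protter~\cite{LevineProtter} in higher order, see also~\cite{Laptev}. Many lower order corrections have been added to these bounds; we refer to Ji and Luo~\cite{JiLuo} for recent ones. The sharp constant has been reached on special classes of domains, by way of the case $m=1$, which implies all the others. These classes include certain products~\cite{Laptev}, balls and annuli~\cite{FLPS1,FLPS2} and, in a recent preprint of Tang and Wang~\cite{TangWang}, bounded simply connected planar domains, see also~\cite{Baur}. We have not found in the literature any pair $(m,n)$ with $n\ge2$ for which \eqref{GP} is established on all domains.

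A related question is how the plate spectra compare with the Dirichlet spectrum. El~Chami, Ginoux, Habib, Makhoul and Raulot~\cite{EGHMR} introduced the problems of order two on differential forms and showed that
\begin{equation}\label{chain}
\lambda_1<\bigl(\Gamma_1^{(2)}\bigr)^{1/2}<\Lambda_1^{(2,1)}
\end{equation}
holds in every degree on a compact manifold with boundary. For planar domains, Payne~\cite{Payne} proved that $\lambda_2\le\Lambda_1^{(2,1)}$, see also~\cite{Friedlander}, and conjectured that
\begin{equation}\label{PayneConj}
\lambda_{k+1}\le\Lambda_k^{(2,1)}\qquad\textrm{for all }k\ge1.
\end{equation}
Buoso and Lotoreichik~\cite{BuosoLotoreichik} have shown that \eqref{PayneConj} fails on cylinders and hemispheres.

In this paper, we prove that \emph{in each dimension the generalized P\'olya conjecture is true for all but finitely many orders}. There is an integer $m_0$, depending only on $n$, such that
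\begin{equation}\label{main}
\bigl(\Gamma_k^{(m)}\bigr)^{\frac1{2m}}\ge W_k^{1/2}+\frac{m}{50}\biggl(\frac{\omega_n}{|\Omega|}\biggr)^{1/n}
\end{equation}
for all $m\ge m_0$, all $\Omega$ and all $k\ge1$, see Corollary~\ref{c:polya}. This follows from Theorem~\ref{t:polya}, which bounds the counting function by the Weyl term of an inner parallel set of $\Omega$, with no remainder. For the same orders we obtain in Theorem~\ref{t:payne} a strong analogue of~\eqref{PayneConj},
\begin{equation}\label{main2}
\lambda_{k+\lceil c_n m k^{1-1/n}\rceil}\le\bigl(\Gamma_k^{(m)}\bigr)^{1/m},
\end{equation}
where $c_n>0$ depends only on $n$. Corollary~\ref{c:forms} carries both inequalities over to the buckling problems and to differential forms.

The proof sets a gain against a loss, both of the size of a surface term. In Section~\ref{s:problems}, we show that a clamped function of frequency at most one is exponentially small in a boundary layer of width proportional to $m$. It can therefore be cut off to a smaller set, and the volume of the layer is gained. In Section~\ref{s:count}, we count Dirichlet eigenvalues on the smaller set, with a loss bounded by a constant times its perimeter. Here the classical bracketing estimate~\cite{Courant,NetrusovSafarov} is not sufficient, because its logarithmic factor would force $m$ to grow with $k$. We use instead the oscillation theory of an ordinary differential system in one coordinate. In Section~\ref{s:eigen}, we check that the gain exceeds the loss when $m$ is large.

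Finally, we stress that the threshold $m_0$ given by the proof is effective but large. We do not obtain \eqref{GP} for $m=1$ or $m=2$, nor Payne's conjecture~\eqref{PayneConj} itself.

\section{The clamped plate and buckling problems of order $m$}\label{s:problems}

Functions are complex-valued and $\hat f$ denotes the unitary Fourier transform of $f$. The letter $C$ stands for positive constants which depend only on $n$, and ``for large $m$'' means for all $m$ beyond a threshold which depends only on $n$. We put $L_n=(2\pi)^{-n}\omega_n$ and
\[
\delta(x)=\dist(x,\R^n\setminus\Omega),\qquad \Omega_\rho=\{x\in\R^n\mid\delta(x)>\rho\}.
\]

\subsection{Variational characterizations}

Write $\|\nabla^mf\|^2=\int|\xi|^{2m}|\hat f|^2\dd\xi$. The eigenvalues of \eqref{clamped} and \eqref{buckling} are given by
\begin{equation}\label{minmax}
\Gamma_k^{(m)}=\inf_E\max_{f\in E\setminus\{0\}}\frac{\|\nabla^mf\|^2}{\|f\|^2},\qquad
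\Lambda_k^{(m,j)}=\inf_E\max_{f\in E\setminus\{0\}}\frac{\|\nabla^mf\|^2}{\|\nabla^jf\|^2},
\end{equation}
where $E$ runs over the $k$-dimensional subspaces of $C_c^\infty(\Omega)$. H\"older's inequality gives $\|\nabla^jf\|\le\|\nabla^mf\|^{j/m}\|f\|^{1-j/m}$. Hence, as in \eqref{chain},
\begin{equation}\label{holder}
\bigl(\Gamma_k^{(j)}\bigr)^{1/j}\le\bigl(\Gamma_k^{(m)}\bigr)^{1/m}\le\bigl(\Lambda_k^{(m,j)}\bigr)^{1/(m-j)}.
\end{equation}
For $t>0$ we define the counting function
\[
N_m(\Omega,t)=\#\bigl\{k\ge1\mid\Gamma_k^{(m)}<t^{2m}\bigr\}.
\]
Since $N_m(\Omega,t)=N_m(t\Omega,1)$, the proofs will be given for $t=1$.

We introduce two Hermitian forms on $C_c^\infty(\R^n)$,
\[
q(f)=\|\nabla f\|^2-\|f\|^2,\qquad \sigma(f)=\frac1m\bigl(\|\nabla^mf\|^2-\|f\|^2\bigr)-q(f).
\]
By \eqref{minmax}, $N_1(\Omega,1)$ and $N_m(\Omega,1)$ are the largest dimensions of subspaces of $C_c^\infty(\Omega)$ on which $q$ and $q+\sigma$, respectively, are negative definite. For $a\ge0$ and $m\ge3$ we have
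\[
a^m-1-m(a-1)=(a-1)^2\sum_{i=0}^{m-2}(m-1-i)a^i\ge(a-1)^2\bigl(1+a^{m-2}\bigr),
\]
and therefore
\begin{equation}\label{slack}
\int_{\R^n}\bigl(|\xi|^2-1\bigr)^2\bigl(1+|\xi|^{2m-4}\bigr)|\hat f|^2\dd\xi\le m\,\sigma(f).
\end{equation}

\subsection{The boundary layer}

Let $K(x)$ be the multiple of $(1+|x|)^{-n-2}$ whose integral over $\R^n$ equals $1$. The next lemma is the only place where the clamped boundary conditions are used.

\begin{Lemma}\label{l:layer}
The following holds for large $m$. Let $g\in C_c^\infty(\Omega)$ and define $h$ by $\hat h=|\xi|^{m-2}\mathbf 1_{\{|\xi|\ge2\}}\hat g$. Then
\begin{equation}\label{layer}
|g(x)|^2\le2^{-m}\bigl(K*\bigl(|g|^2+|h|^2\bigr)\bigr)(x)\qquad\textrm{whenever }\delta(x)\le\frac m{25}.
\end{equation}
\end{Lemma}

\begin{proof}
Put $l=m-n-3$ and $r=m/25$. Fix $\phi\in C_c^\infty(\{|\xi|<3\})$ with $\phi=1$ on $\{|\xi|\le2\}$. For a unit vector $e$ we have
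\[
\partial_e^lg=k_1*g+k_2*h,
\]
where $k_1$ and $k_2$ are the convolution kernels of the Fourier multipliers
\[
({\rm i}e\cdot\xi)^l\phi(\xi)\qquad\textrm{and}\qquad\Bigl(\frac{{\rm i}e\cdot\xi}{|\xi|}\Bigr)^l\,\frac{1-\phi(\xi)}{|\xi|^{n+1}}.
\]
The derivatives of order at most $n+2$ of these multipliers have $L^1$ norms at most $Cl^{n+2}3^l\le C4^l$. Hence $|k_1|+|k_2|\le C4^lK$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{derivative}
\bigl|\partial_e^lg\bigr|^2\le C\,4^{2l}\,K*\bigl(|g|^2+|h|^2\bigr)\qquad\textrm{on }\R^n.
\end{equation}

There is nothing to prove if $x\notin\Omega$. Otherwise, let $x_0\notin\Omega$ satisfy $|x-x_0|=\delta(x)\le r$, and let $e$ be the direction of $x-x_0$. As $g$ vanishes near $x_0$, Taylor's formula yields
\[
|g(x)|\le\frac{r^l}{l!}\max_{z\in[x_0,x]}\bigl|\partial_e^lg(z)\bigr|.
\]
For $|z-x|\le r$ we have $K(z-\cdot)\le(1+r)^{n+2}K(x-\cdot)$. Together with \eqref{derivative}, this gives
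\[
|g(x)|^2\le C(1+r)^{n+2}\biggl(\frac{(4r)^l}{l!}\biggr)^2\bigl(K*\bigl(|g|^2+|h|^2\bigr)\bigr)(x).
\]
Since $l!\ge(l/{\rm e})^l$ and $4{\rm e}/25<1/2$, we have $(4r)^l/l!\le2^{-l}$ for large $m$. The lemma follows because $C(1+r)^{n+2}4^{-l}\le2^{-m}$ for large $m$.
\end{proof}

\section{Counting eigenvalues by slicing}\label{s:count}

\subsection{A one-dimensional estimate}

We start with a bound for a Sturm--Liouville system whose two coefficients are inverse to each other. Such a system splits into two unitary evolutions, so that no regularity of the coefficient is needed. Counting eigenvalues through the increasing eigenphases of a unitary matrix is classical, see~\cite[Chapter~10]{Atkinson}. In the context of P\'olya's conjecture, the idea of recovering the Weyl term as the total phase of a unitary monodromy is due to Tang and Wang~\cite{TangWang}, who work along the boundary curve of a planar domain.

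\begin{Lemma}\label{l:oned}
Let $I=[s_0,s_1]$, let $\cH$ be a separable Hilbert space and let $(R(s))_{s\in I}$ be a bounded, weakly measurable family of nonnegative operators on $\cH$. Let $E$ be a finite-dimensional space with a Hermitian form $b$, and let $f\mapsto u_f$ be a linear map from $E$ to the functions of $C^1(I;\cH)$ which vanish at $s_0$ and $s_1$. Assume that
\begin{gather}
2\re\int_I\langle u_f',v\rangle\dd s\le b(f)+\int_I\langle Rv,v\rangle\dd s,\label{hyp1}\\
b(f)<\int_I\langle Ru_f,u_f\rangle\dd s\label{hyp2}
\end{gather}
for all $f\in E\setminus\{0\}$ and all bounded measurable $v\colon I\to\cH$. Then
\[
\dim E\le\frac1\pi\int_I\tr R(s)\dd s.
\]
\end{Lemma}

\begin{proof}
Let orthogonal projections $\Pi$ of finite rank increase to the identity. Then $\int\langle R\Pi u_f,\Pi u_f\rangle$ converges to $\int\langle Ru_f,u_f\rangle$. Since $E$ is finite-dimensional, we can fix $\Pi$, of rank $N$, so that \eqref{hyp2} remains true with $\Pi u_f$ in place of $u_f$. We identify the range of $\Pi$ with $\C^N$ and, for $\varepsilon>0$, we put $A=\Pi R\Pi+\varepsilon$ on $\C^N$. The choice $v=A^{-1}\Pi u_f'$ in \eqref{hyp1} shows that $u=\Pi u_f$ satisfies
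\[
\int_I\bigl\langle A^{-1}u',u'\bigr\rangle\dd s\le b(f)<\int_I\langle Au,u\rangle\dd s\qquad\textrm{for }f\ne0.
\]
In particular, $f\mapsto\Pi u_f$ is injective. By the min-max principle, the problem
\begin{equation}\label{SL}
-\bigl(A^{-1}u'\bigr)'=\tau^2Au,\qquad u(s_0)=u(s_1)=0
\end{equation}
has at least $\dim E$ eigenvalues $\tau^2$ with $0<\tau<1$, counted with multiplicity.

For real $\tau$, let $U(s,\tau)$ be the unitary matrix defined by $\partial_sU={\rm i}\tau AU$ and $U(s_0,\tau)={\rm Id}$. We set
\[
M(\tau)=U(s_1,-\tau)^*U(s_1,\tau).
\]
If $u$ solves \eqref{SL}, then the functions $y_\pm=\tau^{-1}A^{-1}u'\pm{\rm i}u$ satisfy $y_\pm'=\pm{\rm i}\tau Ay_\pm$, and they coincide at both ends of $I$. Thus $u\mapsto y_+(s_0)$ embeds the eigenspace of \eqref{SL} into $\ker(M(\tau)-{\rm Id})$.

Let $B_\pm=\int_IU(s,\pm\tau)^*A(s)U(s,\pm\tau)\dd s$. By Duhamel's formula,
\[
-{\rm i}M^*\partial_\tau M=B_++M^*B_-M.
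\]
This matrix is positive definite and its trace is $2\int_I\tr A\dd s$. The family $M$ is unitary and real-analytic, with $M(0)={\rm Id}$. It therefore has analytic orthonormal eigenvectors $e_i(\tau)$ and eigenvalues ${\rm e}^{{\rm i}\vartheta_i(\tau)}$ with $\vartheta_i(0)=0$, see~\cite[Section~II.6]{Kato}. We have $\vartheta_i'=\langle-{\rm i}M^*\partial_\tau Me_i,e_i\rangle>0$. Hence each $\vartheta_i$ meets $2\pi\mathbb Z$ at most $\vartheta_i(1)/(2\pi)$ times on $(0,1)$, and
\[
\dim E\le\frac1{2\pi}\sum_{i=1}^N\vartheta_i(1)=\frac1\pi\int_I\tr A\dd s\le\frac1\pi\int_I\tr R\dd s+\frac{\varepsilon N|I|}{\pi}.
\]
It remains to let $\varepsilon\to0$.
\end{proof}

\subsection{A bound in terms of volume and perimeter}

We now deduce the estimate that will be applied after cutting off. It allows a potential $w$, which will account for the tails of the kernel $K$ in Lemma~\ref{l:layer}.

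\begin{Proposition}\label{p:count}
Let $S\subset\R^n$ be a bounded measurable set and let $P\ge0$ satisfy
\begin{equation}\label{perimeter}
|S\mathbin{\triangle}(S+z)|\le P|z|\qquad\textrm{for all }z\in\R^n.
\end{equation}
Let $w\colon\R^n\to[0,1]$ be measurable and vanish outside $S$. Let $E$ be a finite-dimensional space of smooth functions supported in $S$, such that $q(f)<\int w|f|^2$ for all $f\in E\setminus\{0\}$. Then
\[
\dim E\le L_n|S|+C\biggl(P+\int_{\R^n}w\dd x\biggr).
\]
\end{Proposition}

\begin{proof}
Put $d=n-1$ and write $x=(s,y)\in\R\times\R^d$. We regard $f\in E$ as a function of $s$ with values in $\cH=L^2(\R^d)$. In this proof, $\|\cdot\|$ is the norm of $\cH$ or of $\cH\oplus\cH$, a prime denotes $\partial_s$, and $\eta$ is the variable dual to $y$. We use the Fourier multipliers
\[
\kappa(\eta)=\bigl(1-|\eta|^2\bigr)_+^{1/2},\qquad\mu(\eta)=\bigl|1-|\eta|^2\bigr|^{1/2}.
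\]
Let $\Pi_0$, $\Pi_1$, $\Pi_2$ be the projections onto the frequencies $|\eta|<1$, $1\le|\eta|<3$ and $|\eta|\ge3$, and let $f_i=\Pi_if$. Let $\chi_s$ be the indicator function of the slice $S_s=\{y\mid(s,y)\in S\}$, acting by multiplication. We define $T_s\colon\cH\to\cH\oplus\cH$ by
\[
T_sg=\bigl([\kappa,\chi_s]g,\ w(s,\cdot)^{1/2}g\bigr).
\]
The commutator $[\kappa,\chi_s]=[\kappa-\frac12,\chi_s-\frac12]$ has norm at most $\frac12$, so that $\|T_s\|^2\le\frac54$.

\medskip
\emph{Step 1: a Hilbert--Schmidt estimate.} Consider $X_s=T_s(\Pi_0+\Pi_1)\mu^{-1/2}$, defined at first on the dense set of functions whose Fourier transform vanishes near the unit sphere. Its kernel in the Fourier variables gives
\begin{equation}\label{HSnorm}
(2\pi)^d\|X_s\|_\HS^2=\int_{\R^d}|\hat\chi_s(\zeta)|^2\Phi(\zeta)\dd\zeta+\int_{\R^d}w(s,y)\dd y\int_{|\eta|<3}\frac{{\rm d}\eta}{\mu(\eta)},
\end{equation}
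where
\[
\Phi(\zeta)=\int_{|\eta|<3}\frac{(\kappa(\eta+\zeta)-\kappa(\eta))^2}{\mu(\eta)}\dd\eta.
\]
As $1/\mu$ is locally integrable, $\Phi\le C$. Thus $X_s$ extends to a Hilbert--Schmidt operator with $\|X_s\|_\HS^2\le C|S_s|$, which is bounded in $s$.

For real numbers $\alpha$ and $\beta\ne0$ we have
\[
\bigl(\alpha_+^{1/2}-\beta_+^{1/2}\bigr)^2\le\min\biggl(|\alpha-\beta|,\frac{|\alpha-\beta|^2}{|\beta|}\biggr)\le\frac{|\alpha-\beta|^{5/4}}{|\beta|^{1/4}}.
\]
We take $\alpha=1-|\eta+\zeta|^2$ and $\beta=1-|\eta|^2$. Since $\bigl|1-|\eta|^2\bigr|^{-3/4}$ is locally integrable, we obtain
\begin{equation}\label{Phi}
\Phi(\zeta)\le C\min\bigl(1,|\zeta|^{5/4}\bigr).
\end{equation}
On the other hand, Plancherel's identity and \eqref{perimeter} give, for $z\in\R^d$,
\[
2\iint|\hat\chi_s(\zeta)|^2(1-\cos(z\cdot\zeta))\dd\zeta\dd s\le P|z|.
\]
Average this inequality over a centred Gaussian vector $z$ of covariance $r^{-2}{\rm Id}$. The mean of $1-\cos(z\cdot\zeta)$ is at least $1-{\rm e}^{-1/2}$ when $|\zeta|\ge r$, and so
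\[
\iint_{|\zeta|\ge r}|\hat\chi_s(\zeta)|^2\dd\zeta\dd s\le\frac{CP}r\qquad\textrm{for all }r>0.
\]
Multiplying by $\frac54r^{1/4}$ and integrating over $0<r<1$, we get $\iint|\hat\chi_s|^2\min(1,|\zeta|^{5/4})\le CP$. In view of \eqref{HSnorm} and \eqref{Phi}, we have proved that
\begin{equation}\label{J}
J:=\int_\R\|X_s\|_\HS^2\dd s\le C\biggl(P+\int_{\R^n}w\dd x\biggr).
\end{equation}

\medskip
\emph{Step 2: the frequencies $|\eta|\ge1$.} Let $f\in E\setminus\{0\}$. Since $\chi_sf=f$, we have $(1-\chi_s)\kappa f=[\kappa,\chi_s]f$. Hence $\|\kappa f\|^2+\|w^{1/2}f\|^2=\|\chi_s\kappa f\|^2+\|T_sf\|^2$, and the assumption on $f$ reads
\[
\int_\R\bigl(\|f'\|^2+\|\mu f_1\|^2+\|\mu f_2\|^2\bigr)\dd s<\int_\R\bigl(\|\chi_s\kappa f\|^2+\|T_sf\|^2\bigr)\dd s.
\]
We have $\|T_sf\|^2\le3\sum_i\|T_sf_i\|^2$ and $3\|T_sf_2\|^2\le4\|f_2\|^2\le\|\mu f_2\|^2$. Therefore
\begin{equation}\label{step2}
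\int_\R\bigl(\|f'\|^2+\|\mu f_1\|^2-3\|T_sf_1\|^2\bigr)\dd s<\int_\R\bigl(\|\chi_s\kappa f\|^2+3\|T_sf_0\|^2\bigr)\dd s.
\end{equation}

We remove the term $T_sf_1$ by the Birman--Schwinger argument. On $L^2(\R;\cH)$, consider the operator $Z=T_s\Pi_1(-\partial_s^2+\mu^2)^{-1/2}$, again defined by density. Its squared Hilbert--Schmidt norm is
\[
\frac1{2\pi}\iint\bigl\|T_s\Pi_1\bigl(\tau^2+\mu^2\bigr)^{-1/2}\bigr\|_\HS^2\dd\tau\dd s=\frac12\int_\R\|X_s\Pi_1\|_\HS^2\dd s\le\frac J2.
\]
So $Z^*Z$ has at most $3J$ eigenvalues larger than $\frac16$. Let $E'$ be the space of those $f\in E$ for which $(-\partial_s^2+\mu^2)^{1/2}f_1$ is orthogonal to the corresponding eigenvectors. Then $\dim E\le\dim E'+3J$, and
\[
3\int_\R\|T_sf_1\|^2\dd s\le\frac12\int_\R\bigl(\|f_1'\|^2+\|\mu f_1\|^2\bigr)\dd s\qquad\textrm{for }f\in E'.
\]
Inserting this into \eqref{step2}, we find that every $f\in E'\setminus\{0\}$ satisfies
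\begin{equation}\label{step2bis}
b(f):=\int_\R\Bigl(\|f'\|^2-\frac12\|f_1'\|^2\Bigr)\dd s<\int_\R\bigl(\|\chi_s\kappa f\|^2+3\|T_sf_0\|^2\bigr)\dd s.
\end{equation}

\medskip
\emph{Step 3: the frequencies $|\eta|<1$.} We apply Lemma~\ref{l:oned} to $E'$, on an interval $I$ whose interior contains the projection of $S$ to the $s$-axis, with
\[
u_f=\kappa^{1/2}f,\qquad R(s)=\kappa^{1/2}\chi_s\kappa^{1/2}+3\,\Pi_0X_s^*X_s\Pi_0.
\]
Since $u_f=\mu^{1/2}f_0$, we have $X_s\Pi_0u_f=T_sf_0$. Thus \eqref{step2bis} is exactly \eqref{hyp2}.

To check \eqref{hyp1}, let $v\in\cH$ and put $g=\chi_s\kappa^{1/2}v$. As $\Pi_1\kappa=0$, the projection $\Pi_1$ maps the first component of $X_s\Pi_0v$ to $-\Pi_1g$. Hence $\|\Pi_1g\|\le\|X_s\Pi_0v\|$. Moreover $\chi_sf'=f'$, so that $\langle u_f',v\rangle=\langle f',g\rangle$. It follows that
\begin{align*}
2\re\langle u_f',v\rangle&\le\|f'-f_1'\|^2+\|g-\Pi_1g\|^2+\frac12\|f_1'\|^2+2\|\Pi_1g\|^2\\
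&=\|f'\|^2-\frac12\|f_1'\|^2+\|g\|^2+\|\Pi_1g\|^2\\
&\le\|f'\|^2-\frac12\|f_1'\|^2+\langle R(s)v,v\rangle.
\end{align*}
Integrating in $s$ gives \eqref{hyp1}.

Finally, $\int_{\R^d}\kappa\dd\eta=\omega_n/2$ is the volume of half of the unit ball of $\R^n$. Therefore
\[
\tr\bigl(\kappa^{1/2}\chi_s\kappa^{1/2}\bigr)=(2\pi)^{-d}\,\frac{\omega_n}2\,|S_s|=\pi L_n|S_s|.
\]
Lemma~\ref{l:oned} yields $\dim E'\le L_n|S|+\frac3\pi J$. Hence $\dim E\le L_n|S|+4J$, and we conclude by \eqref{J}.
\end{proof}

\section{Eigenvalues of the clamped plate and buckling operators of large order}\label{s:eigen}

\subsection{P\'olya's inequality}

In this subsection we prove the main result. It says that, for large $m$, the counting function is bounded by the Weyl term of a set strictly smaller than $\Omega$.

\begin{Theorem}\label{t:polya}
For every $n\ge2$ there is an integer $m_0=m_0(n)$ with the following property. If $m\ge m_0$ and $\Omega\subset\R^n$ is an open set of finite measure, then
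\begin{equation}\label{polya}
N_m(\Omega,t)\le\frac{\omega_n}{(2\pi)^n}\,t^n\,\Bigl|\Bigl\{x\in\Omega\Bigm|\dist(x,\partial\Omega)>\frac m{50t}\Bigr\}\Bigr|\qquad\textrm{for all }t>0.
\end{equation}
\end{Theorem}

\begin{proof}
By scaling, we may assume that $t=1$. Let $E\subset C_c^\infty(\Omega)$ be a subspace of dimension $N_m(\Omega,1)$ on which $q+\sigma$ is negative definite. We put
\[
\rho=\frac m{50},\qquad\ell=\frac m{200\sqrt n},
\]
and take $m$ so large that $\ell\ge1$.

\medskip
\emph{Step 1: the smaller set.} Tile $\R^n$ by a grid of closed cubes $Q$ of side $\ell$, and let $3Q$ be the cube with the same centre as $Q$ and side $3\ell$. Let $S$ be the union of those $Q$ for which $3Q\subset\Omega_\rho$. There are finitely many of them, possibly none. Let $F$ be the number of faces of the grid which lie in $\partial S$, and let $P=F\ell^{n-1}$.

Under a translation by $z$, each face sweeps out a volume at most $\ell^{n-1}|z|$. Hence \eqref{perimeter} holds. Each of the $F$ faces belongs to a cube which is not part of $S$ but is adjacent to a cube of $S$, and is therefore contained in $\Omega_\rho$. Since a cube has $2n$ faces, we get
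\begin{equation}\label{gain}
P\le\frac{2n}\ell\,|\Omega_\rho\setminus S|.
\end{equation}

Let $S'=\{x\mid\dist(x,\R^n\setminus S)>1\}$ and $A=\R^n\setminus S'$. The set $S\setminus S'$ lies within distance $1$ of the $F$ faces, so that
\begin{equation}\label{collar}
|S\setminus S'|\le2F(\ell+2)^{n-1}\le CP.
\end{equation}
A point outside $S$ lies in a cube $Q$ with $3Q\not\subset\Omega_\rho$. It follows that
\begin{equation}\label{Alayer}
\delta\le\rho+2\sqrt n\,\ell+1=\frac{3m}{100}+1\le\frac m{25}\qquad\textrm{on }A.
\end{equation}
We define $w=\mathbf 1_{S'}\,(K*\mathbf 1_A)$. Then $0\le w\le1$ and, by \eqref{perimeter} and \eqref{collar},
\begin{equation}\label{intw}
\int_{\R^n}w\dd x=\int_{\R^n}K(z)\,|S'\setminus(S'+z)|\dd z\le\int_{\R^n}K(z)\bigl(P|z|+|S\setminus S'|\bigr)\dd z\le CP.
\end{equation}

\medskip
\emph{Step 2: cutting off.} Let $f\in E$. By \eqref{Alayer}, we may integrate \eqref{layer} over $A$, with $g=f$. Here $\|h\|^2\le m\sigma(f)$ by \eqref{slack}, and $K*\mathbf 1_A\le\mathbf 1_A+w\le1$. Hence
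\[
\int_A|f|^2\dd x\le2^{-m}\biggl(\int_A|f|^2\dd x+\int_{\R^n}w|f|^2\dd x+m\sigma(f)\biggr).
\]
For large $m$ this implies
\begin{equation}\label{small}
5\int_A|f|^2\dd x\le\int_{\R^n}w|f|^2\dd x+\sigma(f).
\end{equation}

By mollifying a function of the distance to $\R^n\setminus S$, we obtain a smooth $\alpha\colon\R^n\to[0,\frac\pi2]$ which is supported in $S$, equals $\frac\pi2$ on $S'$ and satisfies $|\nabla\alpha|\le2$. Put $\tilde f=f\sin\alpha$. The usual IMS localization identity
\[
q(f\sin\alpha)+q(f\cos\alpha)=q(f)+\int_{\R^n}|\nabla\alpha|^2|f|^2\dd x
\]
and the bound $q(f\cos\alpha)\ge-\int_A|f|^2$ give $q(\tilde f)\le q(f)+5\int_A|f|^2$. Since $\tilde f=f$ wherever $w\ne0$, it follows from \eqref{small} that
\[
q(\tilde f)-\int_{\R^n}w|\tilde f|^2\dd x\le q(f)+\sigma(f)<0\qquad\textrm{for }f\in E\setminus\{0\}.
\]
In particular, the map $f\mapsto\tilde f$ is injective on $E$, and its image satisfies the assumptions of Proposition~\ref{p:count}.

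\medskip
\emph{Step 3: conclusion.} By Proposition~\ref{p:count}, \eqref{intw} and \eqref{gain},
\[
\dim E\le L_n|S|+CP\le L_n|S|+\frac Cm\,|\Omega_\rho\setminus S|.
\]
For large $m$ we have $C/m\le L_n$. As $S\subset\Omega_\rho$, we obtain $\dim E\le L_n|\Omega_\rho|$, which is \eqref{polya}.
\end{proof}

The generalized P\'olya conjecture for these orders follows, with a second term.

\begin{Corollary}\label{c:polya}
Let $m\ge m_0(n)$ and let $\Omega\subset\R^n$ be a nonempty open set of finite measure. Then, for all $k\ge1$,
\[
\bigl(\Gamma_k^{(m)}\bigr)^{\frac1{2m}}\ge2\pi\biggl(\frac k{\omega_n|\Omega|}\biggr)^{1/n}+\frac m{50}\biggl(\frac{\omega_n}{|\Omega|}\biggr)^{1/n}.
\]
In particular, \eqref{GP} holds and is strict.
\end{Corollary}

\begin{proof}
Let $t^{2m}>\Gamma_k^{(m)}$ and $\rho=m/(50t)$. By Theorem~\ref{t:polya}, $k\le L_nt^n|\Omega_\rho|$. The set $\Omega_\rho$ is thus nonempty, and its Minkowski sum with the open ball of radius $\rho$ lies in $\Omega$. The Brunn--Minkowski inequality gives
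\[
(k/L_n)^{1/n}\le t|\Omega_\rho|^{1/n}\le t|\Omega|^{1/n}-\frac m{50}\,\omega_n^{1/n}.
\]
We conclude by letting $t^{2m}$ decrease to $\Gamma_k^{(m)}$.
\end{proof}

\begin{Remarks}\quad
\begin{enumerate}\itemsep=0pt
\item The width of the layer in \eqref{polya} has the optimal order in $m$ and $t$. Indeed, on the cube $(0,a)^n$, the function $\prod_i\sin^m(\pi x_i/a)$ belongs to $H_0^m$ and is a trigonometric polynomial with frequencies at most $\pi m\sqrt n/a$. By Parseval's identity on $(-a,a)^n$, the counting function is positive for $t>\pi m\sqrt n/a$. Hence $\frac1{50}$ cannot be replaced by any number larger than $\frac\pi2\sqrt n$.
\item The first formula of \eqref{minmax} defines $\Gamma_k^{(m)}$ for all real $m>0$, and the first inequality of \eqref{holder} remains true. So \eqref{GP} holds for all real $m\ge m_0(n)$. Some lower bound on the order is necessary, since \eqref{GP} fails on the disk for small $m>0$, as shown by Kwa\'snicki, Laugesen and Siudeja~\cite{KLS}. Corollary~\ref{c:polya} shows that the infimum of the orders for which \eqref{GP} holds on all domains is finite in every dimension. P\'olya's conjecture asserts that it is at most~$1$.
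\end{enumerate}
\end{Remarks}

\subsection{Comparison with the Dirichlet problem}

The boundary layer which is lost for the clamped problem is still available to the membrane. Combined with Theorem~\ref{t:polya}, this observation leads to an inequality of Payne type.

\begin{Theorem}\label{t:payne}
After increasing $m_0(n)$ if necessary, there is a constant $c_n>0$ with the following property. If $m\ge m_0(n)$ and $\Omega\subset\R^n$ is a nonempty open set of finite measure, then
\[
\lambda_{k+\lceil c_nmk^{1-1/n}\rceil}\le\bigl(\Gamma_k^{(m)}\bigr)^{1/m}\qquad\textrm{for all }k\ge1.
\]
\end{Theorem}

\begin{Remark}
The exponent $1-\frac1n$ is optimal. On a bounded smooth strictly convex domain and for fixed $m$, both $N_1(\Omega,t)$ and $N_m(\Omega,t)$ equal $L_n|\Omega|t^n+O(t^{n-1})$, see~\cite[Chapter~1]{SafarovVassiliev}. For the same reason, the second term in Corollary~\ref{c:polya} has the optimal order in $k$.
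\end{Remark}

\begin{proof}[Proof of Theorem~\ref{t:payne}]
It suffices to show that $N_1(\Omega,t)\ge k+c_nmk^{1-1/n}$ whenever $t^{2m}>\Gamma_k^{(m)}$. By scaling, we take $t=1$. Let $E\subset C_c^\infty(\Omega)$ be a subspace of dimension $k$ on which $q+\sigma$ is negative definite, and let $V=\{0<\delta<m/25\}$.

For $f\in E$, we integrate \eqref{layer} over $V$, this time with $g=(\Delta-1)f$. By \eqref{slack} we have $\|g\|^2+\|h\|^2\le m\sigma(f)$. Hence, for large $m$,
\begin{equation}\label{helm}
\int_V|(\Delta-1)f|^2\dd x\le2^{-m}m\,\sigma(f)\le\frac14\sigma(f).
\end{equation}
Let $G\subset C_c^\infty(V)$ be a subspace on which $q(\psi)\le-\frac12\|\psi\|^2$. For $f\in E$ and $\psi\in G$, an integration by parts and \eqref{helm} give
\[
q(f+\psi)\le q(f)+2\|(\Delta-1)f\|_{L^2(V)}\|\psi\|-\frac12\|\psi\|^2\le q(f)+\sigma(f)-\frac14\|\psi\|^2.
\]
The right-hand side is negative unless $f=\psi=0$. Thus the sum $E+G$ is direct, and
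\begin{equation}\label{EG}
N_1(\Omega,1)\ge k+\dim G.
\end{equation}

It remains to construct $G$. Fix a radius $r_0=r_0(n)$ and a nonzero $\psi_0\in C_c^\infty(\{|x|<r_0\})$ with $\|\nabla\psi_0\|^2\le\frac12\|\psi_0\|^2$. We may assume that $m\ge100r_0$. Let $V'=\Omega_{m/100}\setminus\Omega_{m/50}$, and choose a maximal subset of $V'$ whose points are at mutual distance at least $2r_0$. This subset has at least $|V'|/(\omega_n(2r_0)^n)$ elements. The open balls of radius $r_0$ around them are disjoint and contained in $V$. We let $G$ be the span of the corresponding translates of $\psi_0$.

By Theorem~\ref{t:polya}, $|\Omega_{m/50}|\ge k/L_n$. The Minkowski sum of $\Omega_{m/50}$ and of the ball of radius $m/100$ lies in $\Omega_{m/100}$. The Brunn--Minkowski inequality therefore gives
\[
|V'|\ge n\,\omega_n^{1/n}\,\frac m{100}\,|\Omega_{m/50}|^{1-1/n}\ge n\,\omega_n^{1/n}\,\frac m{100}\,(k/L_n)^{1-1/n}.
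\]
Hence $\dim G\ge c_nmk^{1-1/n}$, and the theorem follows from \eqref{EG}.
\end{proof}

\subsection{The buckling problems and differential forms}

Following~\cite{EGHMR}, problems \eqref{clamped} and \eqref{buckling} can be posed for $p$-forms, with $\Delta$ the Hodge Laplacian and $\partial_\nu$ replaced by the covariant derivative $\nabla_\nu$. We denote the eigenvalues by $\Gamma^{(m)}_{k,p}$ and $\Lambda^{(m,j)}_{k,p}$, and we write $\lambda_{k,p}=\Gamma^{(1)}_{k,p}$.

\begin{Corollary}\label{c:forms}
Let $m\ge m_0(n)$, $1\le j\le m-1$ and $0\le p\le n$, and let $\Omega\subset\R^n$ be a nonempty open set of finite measure. Then, for all $k\ge1$,
\[
\bigl(\Lambda_{k,p}^{(m,j)}\bigr)^{\frac1{m-j}}\ge\bigl(\Gamma_{k,p}^{(m)}\bigr)^{\frac1m}>4\pi^2\Biggl(\frac k{\binom np\omega_n|\Omega|}\Biggr)^{2/n}
\qquad\textrm{and}\qquad
\bigl(\Gamma_{k,p}^{(m)}\bigr)^{\frac1m}\ge\lambda_{k+\lceil c_nmk^{1-1/n}\rceil,\,p}.
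\]
\end{Corollary}

\begin{proof}
In a parallel frame, both the operators and the boundary conditions act on each component separately. As in~\cite[Proposition~3.1]{EGHMR}, every spectrum on $p$-forms is thus the scalar one with multiplicities multiplied by $\beta=\binom np$. In other words, the $k$-th eigenvalue on $p$-forms is the scalar eigenvalue of index $k'=\lceil k/\beta\rceil$.

The first chain of inequalities now follows from \eqref{holder} and Corollary~\ref{c:polya}. For the last inequality, put $i=k'+\lceil c_nm(k')^{1-1/n}\rceil$. By Theorem~\ref{t:payne}, $(\Gamma_{k,p}^{(m)})^{1/m}\ge\lambda_i=\lambda_{\beta i,p}$. It remains to note that the integer $\beta i$ is at least $k+c_nmk^{1-1/n}$.
\end{proof}

\end{document}
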